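\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb}

\title{\bf Dual complexes of log Calabi--Yau pairs\\ and the Poincar\'e sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\D}{\mathcal D}
\newcommand{\De}{\Delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\GL}{\operatorname{GL}}

\newcounter{item}[section]
\renewcommand{\theitem}{\thesection.\arabic{item}}
\newcommand{\nr}{\par\medbreak\refstepcounter{item}\noindent
  {\bf(\theitem)}\enspace\ignorespaces}
\newcommand{\head}[1]{\par\medbreak\refstepcounter{item}\noindent
  {\bf(\theitem) #1.}\enspace\ignorespaces}
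\newenvironment{claim}[1]{\head{#1}\slshape}{\par\medbreak}
\newenvironment{proof}{\par\noindent{\sl Proof\/}.\enspace\ignorespaces}
  {\unskip\nobreak\hfill$\square$\par\bigbreak}

\begin{document}
\maketitle

\begin{abstract}
\noindent
If the dual complex of a log Calabi--Yau pair has dimension $n-1\geq2$,
then its fundamental group has order at most $\binom{2n}{n}$.
In particular, the Poincar\'e homology sphere is not the dual complex
of any log Calabi--Yau pair.
\end{abstract}

\section*{Introduction}
A log Calabi--Yau pair is a projective log canonical pair $(X,\De)$ with
$K_X+\De\sim_\Q0$. The way in which the boundary components of
coefficient one meet on a good model is recorded in the dual complex
$\D(X,\De)$. Such pairs are the pieces of degenerate Calabi--Yau varieties.
The basic reference for their topology is the paper \cite{KX} of Koll\'ar
and Xu. They ask whether the dual complex is always the quotient of a sphere
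by a finite group, and they prove this for $\dim X\leq4$.

This paper is about the converse problem: which quotients occur?
The first interesting case is that of 3-manifolds, and the natural test is
the Poincar\'e sphere, the quotient of $S^3$ by the binary icosahedral group
of order 120. It is the one spherical space form which homology cannot tell
from a sphere. I show that it does not occur. The reason is an inequality
which holds in all dimensions: if $\D(X,\De)$ has dimension $n-1\geq2$, then
$$
|\pi_1(\D(X,\De))|\leq\binom{2n}{n}\;.
$$
There is no condition on the dimension of $X$ or on the coefficients of
$\De$. For 3-manifolds the bound is 70.

Koll\'ar and Xu proved that the fundamental group has finite profinite
completion, and by Braun's theorem \cite{Br} the group itself is finite.
Moraga \cite{Mo} showed that only finitely many groups arise in each
dimension. His constant comes from a theorem of Jordan type and is not
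explicit, so it does not exclude any given manifold. On the side of
examples, quotients of toric varieties give $S^{n-1}/G$ for
$G\subset\GL_n(\Z)$. The Poincar\'e sphere is not of this form, as its
covering transformations of order five have irrational trace. But that is no
obstruction in general. Brown \cite{Bro} has realised the lens space
$L(5,1)$, which is the quotient of $S^3$ by just such a transformation.

In the toric case there is a classical way to bound the order of a group
acting freely. It permutes the shortest vectors of a lattice, and these are
few, because two vectors which are congruent modulo 2 have an integral
midpoint. For a general pair there is no lattice on which the group acts.
What remains is the ring of regular functions on $X\setminus\De$. I measure
a function by its poles, and attach to it the exponent of its leading term
at one corner of the boundary. Taking a midpoint now means extracting an
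approximate square root. This can be impossible. Approximate $p$-th roots
for large primes $p$ do exist: one reduces modulo $p$ and applies the
Cartier operator. The place of the parity argument is then taken by a
zero-sum theorem of Zakharov \cite{Z}, which is the source of the binomial
coefficient.

Section 1 recalls the results on dual complexes which are needed, and
singles out the pairs to which the problem will be reduced. Section 2 goes
through some examples by hand. The roots are constructed in Section 3, and
the short Section 4 presents the zero-sum theorem. In Section 5 these are
combined to prove the bound.

\section{Dual complexes of log Calabi--Yau pairs}

\nr\label{strata}%
We work over $\C$ and use the terminology of \cite{KM}. A {\sl log
Calabi--Yau pair\/} consists of a normal projective variety $X$ and an
effective $\Q$-divisor $\De$ such that $(X,\De)$ is log canonical and
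$K_X+\De\sim_\Q0$.

Suppose that $(X,\De)$ is dlt. A {\sl stratum\/} is an irreducible component
of an intersection of one or more components of $\lfloor\De\rfloor$. The
strata are the log canonical centres. At the generic point of a stratum $X$
is smooth and $\De$ is a reduced simple normal crossings divisor. The
intersection of two strata is a union of strata, and on a log Calabi--Yau
pair all minimal strata have the same dimension
\cite[4.16, 4.40, 4.41]{K}.

The {\sl dual complex\/} $\D(X,\De)$ has one $(r-1)$-simplex for each
stratum of codimension $r$. For a log canonical pair one first passes to a
dlt modification. Up to PL homeomorphism the result depends only on the
crepant birational class of the pair \cite{FKX}.

\begin{claim}{Theorem {\rm(Koll\'ar--Xu, Braun)}}\label{cover}%
Let $(X,\De)$ be a dlt log Calabi--Yau pair with $\dim\D(X,\De)\geq2$.
Then $\pi=\pi_1(\D(X,\De))$ is finite. There is a Galois cover
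$(\wt X,\wt\De)\to(X,\De)$ with group $\pi$, \'etale in codimension one,
whose dual complex with its $\pi$-action is the universal cover of
$\D(X,\De)$.
\end{claim}

For the profinite completion of $\pi$ this is \cite[Thm.~2]{KX}. Finiteness
follows by combining \cite{KX} with \cite[Thm.~2]{Br}, see \cite{Mo}. The
pair $(\wt X,\wt\De)$ is again dlt, as the cover is \'etale over the smooth
locus. The group $\pi$ acts freely on its set of strata, because an element
which preserves a simplex fixes its barycentre.

The next two lemmas are variants of reduction steps in \cite{KX}.

\begin{claim}{Lemma}\label{model}%
A log Calabi--Yau pair with non-empty dual complex is crepant birational to
a $\Q$-factorial dlt pair $(X,\De)$ with a surjective morphism $X\to Z$,
$\dim Z<\dim X$, such that $\lfloor\De\rfloor$ is the support of an
effective divisor which is ample over $Z$.
\end{claim}

\begin{proof}
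Start with a $\Q$-factorial dlt model $(X_0,\De_0)$ and put
$E_0=\lfloor\De_0\rfloor$. For small $\ep>0$ the pair $(X_0,\De_0-\ep E_0)$
is klt, and its log canonical class $-\ep E_0$ is not pseudo-effective. By
\cite[Cor.~1.3.3]{BCHM} a minimal model program for it ends with a Mori
fibre space $X_1\to Z$, on which the transform $E_1$ of $E_0$ is relatively
ample. The pair $(X_1,\De_1)$ is crepant birational to $(X_0,\De_0)$. Its
log canonical centres lie in $E_1$, as $(X_1,\De_1-\ep E_1)$ is klt.

Let $g\colon(X,\De)\to(X_1,\De_1)$ be a $\Q$-factorial dlt modification.
The support of $g^*E_1$ is then $\lfloor\De\rfloor$, and it contains all
exceptional divisors. As $X_1$ is $\Q$-factorial, there is an effective
exceptional divisor $T$ with $-T$ ample over $X_1$ \cite[2.62]{KM}.
We take $g^*E_1-\delta T$ for small $\delta>0$.
\end{proof}

\nr{\sl Definition\/}.
A dlt log Calabi--Yau pair $(X,\De)$ of positive dimension is a {\sl maximal
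pair with ample boundary\/} if $\De$ is reduced, $K_X+\De\sim0$, some
stratum is a point, and $\De$ is the support of an effective ample divisor.

\begin{claim}{Lemma}\label{either}%
Let $(X,\De)$ be a dlt log Calabi--Yau pair of dimension $m\geq1$. Suppose
that $K_X$ and $E=\lfloor\De\rfloor$ are $\Q$-Cartier and that $E$ is the
support of an effective ample divisor $A$. Then $\D(X,\De)$ has the rational
cohomology of a point, or $(X,\De)$ is a maximal pair with ample boundary.
\end{claim}

\begin{proof}
We follow \cite[Prop.~31]{KX}. For small $\ep>0$ the pairs $(X,\De-\ep A)$
and $(X,E-\ep A)$ are klt. By Kawamata--Viehweg vanishing, $\OO_X$ and
$\OO_X(K_X+E)$ have no higher cohomology. The sheaf $\OO_X(-E)$ is
Cohen--Macaulay \cite[5.25]{KM}, so $H^j(X,\OO_X(-E))$ is dual to
$H^{m-j}(X,\OO_X(K_X+E))$.

Take a log resolution $Y\to X$ which is an isomorphism over the simple
normal crossings locus. The strict transform $E_Y$ of $E$ has dual complex
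$\D(X,\De)$. The singularities of $X$ are rational and $(X,E)$ is a rational
pair \cite[2.87]{K}, so $\OO_Y$ and $\OO_Y(-E_Y)$ have the same cohomology
as $\OO_X$ and $\OO_X(-E)$. Now $H^i(\D(X,\De),\C)$ injects into
$H^i(E_Y,\OO_{E_Y})$ \cite[Lemma~25]{KX}. The ideal sheaf sequence of $E_Y$
therefore gives an injection of the reduced cohomology
$$
\wt H^i(\D(X,\De),\C)\hookrightarrow H^{i+1}(X,\OO_X(-E))
\cong H^{m-1-i}(X,\OO_X(K_X+E))^*\;.
$$
If the left hand side is not zero, then $i=m-1$, so some stratum is a point.
Moreover $K_X+E$ is then linearly equivalent to an effective divisor. As
$K_X+E\sim_\Q-(\De-E)$, we get $\De=E$ and $K_X+\De\sim0$.
\end{proof}

\head{Poles and exponents}\label{poles}%
Let $(X,\De)$ be a maximal pair with ample boundary, of dimension $n$.
We write $R$ for the coordinate ring of the affine variety $X\setminus\De$.

Each stratum $W$ defines a valuation $v_W$ of the function field, the
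multiplicity at the generic point of $W$. It is the order along the divisor
obtained by blowing up $W$. The {\sl pole vector\/} $d(f)$ of a non-zero
$f\in R$ has one entry for each stratum, namely
$$
d_W(f)=\max(0,-v_W(f))\;.
$$
It vanishes only if $f$ is constant, and it does not change when a constant
is added to $f$. Inequalities between vectors are meant entry by entry.

A {\sl corner\/} is a zero-dimensional stratum $y$ together with an ordering
of the $n$ components of $\De$ through $y$. By (\ref{strata}) every stratum
contains such a point. Local equations $x_1,\dots,x_n$ of these components
are coordinates at $y$. A non-zero $f\in R$ has a Laurent expansion
$\sum c_\beta x^\beta$, in which the exponents are bounded below. The
{\sl exponent\/} $\nu(f)\in\Z^n$ is the lexicographically smallest $\beta$
with $c_\beta\neq0$. This is the valuation used for Okounkov bodies. One has
$\nu(fg)=\nu(f)+\nu(g)$, and a unit at $y$ has exponent zero.

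\section{Lattices and polygons}

\nr\label{toric}%
Let $X$ be a smooth projective toric variety of dimension $n\geq2$ with its
toric boundary. The dual complex is the sphere $S^{n-1}$, triangulated by
the fan. Suppose that the fan is invariant under a finite group
$G\subset\GL_n(\Z)$, which acts freely on the sphere. Then the quotient is a
log Calabi--Yau pair with dual complex $S^{n-1}/G$ (cf.~\cite[Sect.~8]{KX}).

The Hurwitz quaternions form a lattice of rank 4, on which their 24 units
act by left multiplication. So the quotient of $S^3$ by the binary
tetrahedral group is a dual complex. In the same way the icosians, a lattice
of rank 8, give a quotient of $S^7$ by the binary icosahedral group. This
group is therefore not excluded as such.

To bound $|G|$ one argues with Minkowski. Choose an invariant inner product
on the character lattice and consider the shortest non-zero vectors. None of
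them is divisible by 2. If two distinct ones $a$ and $b$ are congruent
modulo 2, then $\frac12(a+b)$ is a shorter lattice vector, so $b=-a$. Hence
there are at most $2(2^n-1)$ of them, and $G$ permutes them freely. In terms
of functions the essential point is that $x^ax^b$ has a square root.

\head{The pentagon}\label{pentagon}%
The Del Pezzo surface of degree 5 has an anticanonical pentagon of lines,
whose complement is given by the well-known equations
$$
y_{i-1}y_{i+1}=y_i+1\;,\qquad i\in\Z/5\;.
$$
The cyclic shift rotates the pentagon, although $\GL_2(\Z)$ has no element
of order five. The product of two copies of the surface has as dual complex
the join of two pentagons, and the quotient by the diagonal action gives
$L(5,1)$ \cite{Bro}. Thus the Poincar\'e sphere is covered by two dual
complexes, with the coprime degrees 24 and 5.

Let us compute exponents. At the vertex of the pentagon where $y_0$
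dominates we have coordinates $x_1=y_4/y_0$ and $x_2=y_1/y_0$. The function
$t=1/y_0$ satisfies $t+t^2=x_1x_2$, so it is $x_1x_2$ times a unit.
Furthermore $y_2=x_2+t$ and $y_3=x_1+t$. The exponents of $y_0,\dots,y_4$
are
$$
(-1,-1),\quad(-1,0),\quad(0,1),\quad(1,0),\quad(0,-1)\;.
$$
The rotation does not act linearly on these points. But they still are the
vertices of a lattice polygon whose only other lattice point is the origin.

\head{A missing square root}\label{nosquare}%
Let $(X,\De)$ be the quotient of $\PP^1\times\PP^1\times\PP^1$ with its
toric boundary by the involution
$$
(x,y,w)\mapsto(x^{-1},y^{-1},-w)\;.
$$
It is a maximal pair with ample boundary. The quotient map is \'etale at the
corners, so at each of them the invariant function $w^2$ has a non-zero
exponent, which is divisible by 2. A function $h$ with $2d(h)\leq d(w^2)$
pulls back to a Laurent polynomial with at most a simple pole along
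$w=\infty$ and no other poles. It is of the form $a+bw$, and invariance
forces $b=0$. So the parity argument does not carry over as it stands.

\section{Roots of regular functions}

\head{The Cartier operator}
Let $Y$ be a smooth variety of dimension $n$ over an algebraically closed
field of characteristic $p>0$. The Cartier operator $C$ is an additive map
on rational $n$-forms, which satisfies $C(g^p\omega)=g\,C(\omega)$ and
depends only on the function field. Let $x_1,\dots,x_n$ be coordinates at a
closed point, and write
$\dlog x=\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_n}{x_n}$. On forms with
poles only along the coordinate hyperplanes one has
\begin{equation}\label{cartier}
C\Big(\sum_\beta c_\beta x^\beta\dlog x\Big)
=\sum_\alpha c_{p\alpha}^{1/p}\,x^\alpha\dlog x\;,
\end{equation}
see \cite[Sect.~1.3]{BK}. Applying this formula at a corner of an
anticanonical divisor goes back to Mehta and Ramanathan \cite{MR}. Its
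compatibility with leading terms has been exploited by Knutson \cite{Kn}.

\begin{claim}{Lemma}\label{order}%
Let $\omega$ be a non-zero rational $n$-form on $Y$.
\begin{itemize}
\item[\rm(a)] For every prime divisor $P$ on $Y$ one has
$\ord_PC(\omega)+1\geq\frac1p(\ord_P\omega+1)$.
\item[\rm(b)] If $\omega=g\dlog x$ is as in \eqref{cartier} and $g$ has
exponent $p\alpha$ with $\alpha\in\Z^n$, then $C(\omega)=g'\dlog x$, where
$g'$ is non-zero and has exponent $\alpha$.
\end{itemize}
\end{claim}

\begin{proof}
For (a) take coordinates at a general point of $P$, with $P$ given by
$x_1=0$. Then $\ord_P\omega+1$ is the smallest $\beta_1$ occurring on the
left of \eqref{cartier}. For (b) note that multiplication by $p$ preserves
the lexicographic order.
\end{proof}

We return to characteristic zero. The following result is our substitute for
the function $(\prod f_i^{m_i})^{1/p}$.

\begin{claim}{Proposition}\label{root}%
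Let $(X,\De)$ be a maximal pair with ample boundary, of dimension $n$. Fix a
corner and non-zero functions $f_1,\dots,f_s\in R$. There are infinitely
many primes $p$ with the following property. If $m_1,\dots,m_s$ are
non-negative integers with
$$
\sum m_i\leq p\qquad\text{and}\qquad 0\neq\sum m_i\,\nu(f_i)\in p\,\Z^n\;,
$$
then there is a non-constant $h\in R$ with $p\,d(h)\leq\sum m_i\,d(f_i)$.
\end{claim}

\begin{proof}
Let $\Omega$ be a rational $n$-form on $X$ with divisor $-\De$. At the
corner it has the form $u\dlog x$ with $u$ a unit. Choose a projective
resolution $Y\to X$ on which each $v_W$ is the order along a prime divisor
$P_W$. Among the $P_W$ are the strict transforms of the components of $\De$.
Let the $Q_j$ be the exceptional prime divisors which are not of the form
$P_W$. The divisor of $\Omega$ on $Y$ is
$$
-\sum P_W+\sum b_jQ_j\;,
$$
with $b_j\geq-1$ because the pair is log canonical. Choose an integer
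$N\geq0$ with $b_j+1\leq N$ and $\ord_{Q_j}f_i\geq-N$ for all $i$ and $j$.
For a vector $e=(e_W)$ of non-negative integers put
$$
L_e=\sum e_WP_W+2N\sum Q_j\;.
$$
A non-zero function $h\in H^0(Y,\OO(L_e))$ has no polar divisor on the
normal variety $X\setminus\De$. So it lies in $R$, and $d(h)\leq e$. We only
consider the finitely many $e$ with $e\leq\sum d(f_i)$.

All these data, including the corner with its coordinates, are defined over
a finitely generated subring $B$ of $\C$. We use a bar for the geometric
fibre over a closed point of $\operatorname{Spec}B$. After inverting an
element of $B$ we may assume the following for every closed point.
\begin{itemize}
\item The variety $\bar Y$ is smooth, projective and irreducible, and maps
birationally to $\bar X$. The $\bar P_W$ and $\bar Q_j$ are distinct prime
divisors. The divisors of $\bar\Omega$ and $\bar f_i$ are the reductions of
those of $\Omega$ and $f_i$.
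\item The $\bar x_i$ are coordinates at the corner, $\bar u$ is a unit
there, and $\nu(\bar f_i)=\nu(f_i)$. For the last condition one inverts the
leading coefficient of $f_i$.
\item $h^0(\bar Y,\OO(\bar L_e))=h^0(Y,\OO(L_e))$ for the vectors $e$ under
consideration. This is the semicontinuity theorem.
\end{itemize}
Infinitely many primes $p$ occur as residue characteristic. We claim that
they all have the stated property.

Let $\sum m_i\nu(f_i)=p\alpha$ with $\alpha\neq0$, and put
$e_W=\big\lfloor\frac1p\sum m_id_W(f_i)\big\rfloor$. Set
$f=\prod\bar f_i^{\,m_i}$, and define a rational function $g$ on $\bar Y$ by
$$
C(f\,\bar\Omega)=g\,\bar\Omega\;.
$$
By Lemma (\ref{order})(b) the function $g$ has exponent $\alpha$, so it is
not constant. We bound its poles with part (a). Along $\bar P_W$ the form
$\bar\Omega$ has a simple pole, so
$$
\ord g\geq\tfrac1p\ord f\geq-\tfrac1p\sum m_id_W(f_i)\;,
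$$
and therefore $\ord g\geq-e_W$. Along $\bar Q_j$ we have $\ord f\geq-pN$,
so
$$
\ord g+b_j+1\geq\tfrac1p(\ord f+b_j+1)\geq-N\;,
$$
and $\ord g\geq-2N$. Along any other prime divisor $f$ is regular and
$\bar\Omega$ has order zero. There $\ord g+1\geq\frac1p$, so $g$ is regular.

We conclude that $1$ and $g$ are independent sections of $\OO(\bar L_e)$.
Hence $h^0(Y,\OO(L_e))\geq2$, and any non-constant section can be taken as
$h$.
\end{proof}

Example (\ref{nosquare}) shows that the statement can fail for an individual
prime.

\section{Zero sums}

\nr
Among more than $2^n$ vectors in $\F_2^n$ two have sum zero. We need the
analogue for sums of $p$ vectors in $\F_p^n$, with a bound independent of
$p$. Repetitions are allowed, but $p$ copies of one member do not count.
Naslund obtained such a bound with the slice rank method, and Zakharov
improved it in his work on the Erd\H{o}s--Ginzburg--Ziv problem. For the
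convenience of the reader we reproduce Zakharov's proof.

\begin{claim}{Proposition {\rm\cite[Prop.~1.3]{Z}}}\label{zero}%
Let $p$ be a prime and let $u_1,\dots,u_s$ be vectors in $\F_p^n$, not
necessarily distinct, with $s\geq\binom{2n-1}{n}+2$. Then there are integers
$0\leq m_i\leq p-1$ with $\sum m_i=p$ and $\sum m_iu_i=0$.
\end{claim}

\begin{proof}
Suppose not. The polynomials of degree less than $n$ in $n$ variables form a
space of dimension $\binom{2n-1}{n}$. So there is a non-zero $c\in\F_p^s$
with $c_s=0$ and $\sum c_iq(u_i)=0$ for all such polynomials $q$. Consider
the polynomial
$$
P(z_1,\dots,z_p)=\prod_{j=1}^n\big(1-(z_{1j}+\dots+z_{pj})^{p-1}\big)
$$
in $p$ vector variables. By assumption $P(u_{i_1},\dots,u_{i_p})$ is 1 if
all indices are equal, and 0 otherwise. Therefore
$$
\Phi(z)=\sum_{i_1,\dots,i_{p-1}}c_{i_1}\cdots c_{i_{p-1}}
P(u_{i_1},\dots,u_{i_{p-1}},z)
$$
satisfies $\Phi(u_t)=c_t^{p-1}$, and takes both values 0 and 1. On the other
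hand, a monomial of $P$ contributes to $\Phi$ only if it has degree at least
$n$ in each of $z_1,\dots,z_{p-1}$. As $P$ has degree $n(p-1)$, such a
monomial does not involve $z_p$. So $\Phi$ is constant, a contradiction.
\end{proof}

\section{The Poincar\'e sphere}

\head{Shortest pole vectors}
Let $(X,\De)$ be a maximal pair with ample boundary, of dimension $n$. We
give pole vectors the Euclidean length $|d|=(\sum_Wd_W^2)^{1/2}$. Let
$\rho>0$ be the minimum of $|d(f)|$ over all non-constant $f\in R$. A pole
vector of length $\rho$ is called {\sl shortest\/}.

One may think of the corresponding functions as the smallest theta functions
of mirror symmetry, or of the bases of Blum and Liu \cite{BL}, but we do not
need a basis of $R$.

\begin{claim}{Proposition}\label{few}%
There are at most $\binom{2n}{n}$ shortest pole vectors.
\end{claim}

\begin{proof}
Fix a corner, and choose a function for each shortest pole vector. If its
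exponent is zero, we subtract the constant term of its expansion. So we may
assume that all exponents are non-zero. Each of them is either positive or
negative in the lexicographic order.

Suppose that there are more than $\binom{2n}{n}=2\binom{2n-1}{n}$ shortest
vectors. Then we find $s=\binom{2n-1}{n}+1$ of our functions, say
$f_1,\dots,f_s$, whose exponents have the same sign. We add $f_0=1$. Choose
a prime $p$ for $f_0,\dots,f_s$ as in Proposition (\ref{root}). By
Proposition (\ref{zero}) there are integers $0\leq m_i\leq p-1$ with
$$
\sum_{i=0}^sm_i=p\;,\qquad\sum_{i=0}^sm_i\,\nu(f_i)\in p\,\Z^n\;.
$$
At least two of the $m_i$ are positive. In particular one with $i\geq1$ is,
and by the choice of sign the second sum is not zero. We obtain a
non-constant $h\in R$ with
$$
0\leq d(h)\leq\sum_{i=0}^s\frac{m_i}{p}\,d(f_i)\;.
$$
The $d(f_i)$ are distinct points of the closed ball of radius $\rho$. As the
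ball is strictly convex, the right hand side lies in its interior. So
$|d(h)|<\rho$, which is impossible.
\end{proof}

\head{Leading strata}
We have to get from functions back to the dual complex. Let $\Gamma$ be the
group of all automorphisms of the scheme $X$ which preserve $\De$. They are
not required to act trivially on the field of constants; this will allow us
to include Galois groups. The group $\Gamma$ acts on $R$ and on the set of
strata, and it permutes the shortest pole vectors.

An ample divisor with support $\De$ has only finitely many translates under
$\Gamma$. By adding them we get an invariant ample Cartier divisor
$A=\sum a_i\De_i$ with all $a_i>0$. For a stratum $W$ put
$a_W=\sum_{\De_i\supset W}a_i$. A non-zero function $g\in H^0(X,\OO(jA))$,
$j\geq1$, satisfies $d_W(g)\leq ja_W$. Equality holds if and only if $g$,
viewed as section of the line bundle $\OO(jA)$, does not vanish identically
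on $W$.

Let $d=d(f)$ be a shortest pole vector. Put $\tau=\max_id_{\De_i}/a_i$, a
positive rational number. If $l$ and $l\tau$ are positive integers, then
$f^l$ is a section of $\OO(l\tau A)$ with pole vector $ld$. So
$d_W\leq\tau a_W$ for all $W$. We call $W$ {\sl leading\/} for $d$ if
$d_W=\tau a_W$. This notion depends only on $d$. The leading strata are
those on which the section $f^l$ does not vanish identically, and at least
one component of $\De$ is leading.

\begin{claim}{Proposition}\label{unique}%
Among the leading strata of a shortest pole vector exactly one is minimal
under inclusion.
\end{claim}

\begin{proof}
Suppose that $V$ and $V'$ are two different minimal leading strata for
$d=d(f)$. Their intersection is a possibly empty union of strata, none of
which is leading. So the section $f^l$ vanishes at all points of $V\cap V'$.
After replacing $l$ by a multiple it vanishes on the scheme-theoretic
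intersection. Then $f^l$ on $V$ and zero on $V'$ glue to a section of
$\OO(l\tau A)$ on $V\cup V'$. By Serre vanishing a power of this section
extends to $X$. Replacing $l$ once more by a multiple we find
$g\in H^0(X,\OO(l\tau A))$ which, as a section, agrees with $f^l$ on $V$ and
vanishes on $V'$. In particular
$$
d_{V'}(g)<l\tau a_{V'}=l\,d_{V'}\;.
$$

Choose a corner on $V$, ordered in such a way that $V$ is locally given by
$x_1=\dots=x_r=0$. Let $x^a$ be the local equation of $A$. The functions
$x^{l\tau a}g$ and $x^{l\tau a}f^l$ are regular at the corner, and have the
same non-zero restriction to $V$. The exponent of a power series with
non-zero restriction to $V$ is that of its restriction, and starts with $r$
zeros. Therefore
$$
\nu(g)=l\,\nu(f)\;,
$$
and the first entry of $\nu(f)$ is $-\tau a_1\neq0$.

We apply Proposition (\ref{root}) to $f$ and $g$, with a prime $p$ which is
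larger than $l$ and than all $d_W(g)$, and with multiplicities $p-l$ and
$1$. This is allowed, as $(p-l)\nu(f)+\nu(g)=p\,\nu(f)$. We get a
non-constant $h\in R$ with
$$
d_W(h)\leq d_W+\frac{d_W(g)-l\,d_W}{p}
$$
for all $W$. The fraction is always less than 1, and it is negative for
$W=V'$. So $d(h)\leq d$ and $d(h)\neq d$. This contradicts the fact that $d$
is shortest.
\end{proof}

\begin{claim}{Theorem}\label{orbit}%
On a maximal pair with ample boundary of dimension $n$ there is a stratum
whose orbit under $\Gamma$ has at most $\binom{2n}{n}$ elements.
\end{claim}

\begin{proof}
Assign to each shortest pole vector its minimal leading stratum. As $A$ is
invariant, this map commutes with $\Gamma$. Its image is a non-empty
invariant set, which by Proposition (\ref{few}) has at most $\binom{2n}{n}$
elements.
\end{proof}

For $n=1$ the bound is attained by $\PP^1$ with two points, and for $n=2$ by
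the Del Pezzo surface of degree 6 with its hexagon.

\begin{claim}{Theorem}\label{main}%
Let $(X,\De)$ be a log Calabi--Yau pair whose dual complex has dimension
$n-1\geq2$. Then $\pi_1(\D(X,\De))$ has order at most $\binom{2n}{n}$.
\end{claim}

\begin{proof}
We may assume that we have a morphism $X\to Z$ as in Lemma (\ref{model}).
Let $\wt X\to X$ be the cover of Theorem (\ref{cover}), with group $\pi$. As
$\pi$ acts freely on the strata of $\wt X$, it suffices to find one orbit
with at most $\binom{2n}{n}$ elements.

Let $k$ be an algebraic closure of the function field $\C(Z)$, and $G$ the
Galois group of $k$ over $\C(Z)$. As an abstract field $k$ is isomorphic to
$\C$, so our results apply over $k$. The geometric generic fibre
$\wt X\times_Z\operatorname{Spec}k$ is a disjoint union of normal projective
varieties of some dimension $m\geq1$. The group $\pi\times G$ acts on it,
and $G$ alone permutes the components transitively, because $\wt X$ is
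irreducible. Let $F$ be a component and $H\subset\pi\times G$ its
stabiliser. The projection $H\to\pi$ is then surjective.

With the induced boundary, $(F,\De_F)$ is a dlt log Calabi--Yau pair, on
which $H$ acts by automorphisms of schemes. It satisfies the assumptions of
Lemma (\ref{either}). Indeed, $K_F$ and $\lfloor\De_F\rfloor$ are pulled
back from the $\Q$-factorial variety $X$, and the divisor of Lemma
(\ref{model}) pulls back to an ample one. Every stratum of $F$ is a
component of the geometric generic fibre of a unique stratum of $\wt X$,
which has the same codimension. This defines a map
$$
\{\text{strata of }F\}\longrightarrow\{\text{strata of }\wt X\}\;,
$$
equivariant with respect to $H\to\pi$. It also shows that
$\dim\D(F,\De_F)\leq n-1$.

Suppose that $\D(F,\De_F)$ has the rational cohomology of a point. By the
Lefschetz fixed point theorem each element of $H$ fixes a point of this
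complex, and therefore preserves a stratum. Its image in $\pi$ preserves a
stratum of $\wt X$ and is trivial. So $\pi$ is trivial.

Otherwise $(F,\De_F)$ is a maximal pair with ample boundary. Its dual
complex has dimension $m-1$, so $m\leq n$. Theorem (\ref{orbit}) gives an
$H$-orbit of at most $\binom{2m}{m}\leq\binom{2n}{n}$ strata of $F$. Its
image is an orbit of $\pi$.
\end{proof}

\begin{claim}{Corollary}\label{poincare}%
If a closed 3-manifold is homeomorphic to the dual complex of a log
Calabi--Yau pair, then its fundamental group has order at most $70$. The
Poincar\'e sphere does not occur, and the only integral homology 3-sphere
which occurs is $S^3$.
\end{claim}

\begin{proof}
We have $\binom84=70<120$. By Perelman's elliptisation theorem an integral
homology 3-sphere with finite fundamental group is $S^3$ or the Poincar\'e
sphere.
\end{proof}

By (\ref{toric}) the best constant for 3-manifolds lies between 24 and 70.
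I do not know its value. In particular the quotient of $S^3$ by the binary
octahedral group, of order 48, remains undecided.

\head{Degenerations}
Let $\mathcal X\to S\ni0$ be a projective family of Calabi--Yau varieties
over a smooth curve, with $K_{\mathcal X}\sim_\Q0$ and with
$(\mathcal X,X_0)$ dlt. The components of the special fibre $X_0$ are log
Calabi--Yau pairs, and their dual complexes are the links of the vertices in
the dual complex of $X_0$ \cite[Par.~15]{KX}. So Theorem (\ref{main})
restricts the singularities of this complex.

\begin{claim}{Corollary}
If the dual complex of $X_0$ is an integral homology manifold of dimension
four, then it is a PL manifold.
\end{claim}

\begin{proof}
In a polyhedral homology manifold all links of dimension at most two are
spheres. So the link of a vertex is a closed 3-manifold with the homology of
$S^3$. By Corollary (\ref{poincare}) it is $S^3$.
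\end{proof}

The argument does not bound the fundamental group of the dual complex of
$X_0$ itself, as a compact Calabi--Yau variety has no non-constant regular
functions. Whether the Poincar\'e sphere is the dual complex of a
degeneration of Calabi--Yau threefolds is a different question, which is not
answered here.

\end{document}
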